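\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\agr}{agr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ten}{\otimes}
\newcommand{\e}{\varepsilon}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\allowdisplaybreaks

\begin{document}
\title{Quantum communication complexity in operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q^*(F)$ be the quantum communication complexity of a Boolean function $F$ with unlimited tensor product entanglement, and let $Q^{co}(F)$ be its analogue in the commuting operator model. Starting from a non-hyperlinear group, we construct finite subsets $U,V$ of a group whose multiplication table is quasirandom for all matrix-valued functions, uniformly in the matrix size. As an application, we obtain total functions on $N$-bit inputs with $Q^{co}(F)=O(\log^2N)$ and $Q^*(F)=N^{\Omega(1)}$. For one-way communication and partial functions the gap is $O(\log N)$ against $N^{\Omega(1)}$, which is the largest possible up to the exponent.
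\end{abstract}
\maketitle

\section{Introduction}
Shared entanglement cannot carry a message, but \emph{teleportation} \cite{tele} and \emph{super-dense coding} \cite{dense} show that it changes the cost of sending one. Gao, Harris and Junge \cite{GHJ} expressed these protocols as isomorphisms of $C^*$-algebras and used them to distinguish between models of entanglement. The question behind their work is Tsirelson's problem: can the commuting operator model be approximated by the tensor product model? Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP} proved that it cannot. In this paper we ask how much communication the difference is worth. We show that the saving can be exponential, even for a total Boolean function.

The separation comes from a statement about multiplication tables. Let $U,V$ be finite subsets of a group, and let $u,u'\in U$ and $v,v'\in V$ be independent and uniform. Write $\tr$ for the normalized trace on $M_m$. The \emph{box norm} of $f:UV\to M_m$ is given by
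\[\|f\|_\square^4=\E\tr\big(f(uv)f(u'v)^*f(u'v')f(uv')^*\big).\]
Every unitary representation has box norm one, including the regular representation with its canonical trace. Throughout, $C$ is an absolute constant which may change from line to line.

\begin{thmx}\label{A}
For every $0<\eta<\frac12$ there exist a group $\Lambda$ and finite subsets $U,V\subset\Lambda$ such that $W=UV$ has the following properties.
\begin{enumerate}
\item[i)] The product $uv$ is uniform on $W$, and $1/\eta\le |W|\le\exp(C\log^2(1/\eta))$.
\item[ii)] For every $m$, every $f:W\to M_m$ with mean zero and $\max_w\|f(w)\|\le1$ satisfies $\|f\|_\square\le\eta$.
\end{enumerate}
\end{thmx}

\noindent The starting point is the recent construction of non-hyperlinear groups by Alekseev, Liu and Thom \cite{ALT,Thom}, in the form given by Gao, Yu and Zhi \cite{GYZ}. That result excludes almost exact matrix models in which one central element is nontrivial. Theorem \ref{A} excludes even weakly correlated models, with no condition on the center.

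The application concerns communication complexity. Alice holds $x$, Bob holds $y$, and they want to compute $F(x,y)\in\{0,1\}$ with error at most $\frac13$. The function is \emph{total} if it is defined on all pairs of $N$-bit strings, and \emph{partial} otherwise. Let $Q^*(F)$ be the number of qubits they must exchange if they share an arbitrary state on a tensor product $H_A\ten H_B$. Let $Q^{co}(F)$ be this number if they act by commuting operators on one Hilbert space. A subscript $\to$ indicates one-way communication. By teleportation, counting classical bits changes each quantity by at most a factor of two.

\begin{thmx}\label{B}
For infinitely many $N$ there exist a total function $F$ and a partial function $F'$ on $N$-bit inputs such that
\begin{enumerate}
\item[i)] $Q^{co}(F)=O(\log^2N)$ and $Q^*(F)=\Omega(N^{1/28})$;
\item[ii)] $Q^{co}_\to(F')=O(\log N)$ and $Q^*_\to(F')=\Omega(N^{1/9})$.
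\end{enumerate}
The commuting protocol for $F$ uses two classical messages. The lower bound for $F$ allows any number of rounds.
\end{thmx}

\noindent We know of no earlier separation between $Q^{co}$ and $Q^*$ for Boolean functions. The games of \cite{MIP,GYZ} are relations, which commuting players solve without communicating. Functions behave differently: a commuting protocol of cost $c$ can be simulated with $2^{O(c)}$ classical bits (Remark \ref{sim}). Thus ii) is optimal up to the exponent. Exponential gaps for total functions were found only recently, by Gavinsky \cite{Gav} between quantum and classical communication, and by Anselm, Kundu, Lalonde and Nayak \cite{AKLN} between one-way quantum communication with and without entanglement. The efficient protocols in those results belong to the tensor product model, which is the weaker model here.

Our protocol is a version of hidden matching \cite{BJK,GKKRW} in which the signs are replaced by elements of $\Lambda$. It allows Bob to test all $k$ diagonals of a $k\times k$ multiplication table using one short message. For the lower bound, we deduce from Theorem \ref{A} that noisy copies of these diagonals satisfy a Khintchine inequality with matrix coefficients, as though they were independent. We combine this with the treatment of Schmidt coefficients of Coudron and Harrow \cite{CH} and the cut-and-paste argument of Jain, Radhakrishnan and Sen \cite{JRS}.

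Section 2 constructs the multiplication tables and proves Theorem \ref{A}. Section 3 proves the Khintchine inequality and Theorem \ref{B}.

\section{Multiplication tables and matrix-valued functions}
For a random matrix $X$ we write $\|X\|_p=(\E\tr|X|^p)^{1/p}$. The box norm has the two expressions
\begin{equation}\label{box}
\|f\|_\square^4=\E_{u,u'}\tr\big|\E_vf(uv)f(u'v)^*\big|^2
=\E_{v,v'}\tr\big|\E_uf(uv)^*f(uv')\big|^2.
\end{equation}
It is a normalized Schatten $4$-norm of the block matrix $[f(uv)]_{u,v}$, so it satisfies the triangle inequality. Two applications of Jensen's inequality give
\begin{equation}\label{jensen}
\|f\|_\square^4\le\E\tr|f(uv)f(u'v)^*|^2
=\E_v\tr\big(\E_u|f(uv)|^2\big)^2\le\|f(uv)\|_4^4.
\end{equation}

We use the following result from \cite[Theorem 1.2 and Section 2.2]{GYZ}.

\begin{theorem}\label{gyz}
There is a finitely presented group $\Gamma_0$ with a central element $J$ of order two such that every homomorphism from $\Gamma_0$ to the unitary group of a tracial ultraproduct of matrix algebras maps $J$ to $1$.
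\end{theorem}

Fix a finite generating set $S\subset\Gamma_0$ with $1\in S=S^{-1}=JS$ such that the relations $uv=w$ which hold among elements of $S$ present $\Gamma_0$. A large ball multiplied by $\{1,J\}$ has this property. Write $S^2$ for the product set $SS$.

\begin{lemma}\label{strict}
Let $U=V=S$. There is $\gamma<1$ such that
\[\|f\|_\square\le\gamma\|f(uv)\|_4\]
for every $m$ and every $f:S^2\to M_m$ with $f(Jb)=-f(b)$ for all $b$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such functions with $\|f(uv)\|_4=1$ and $\|f\|_\square\to1$. We suppress the index, and write $X\approx Y$ if $\|X-Y\|_2\to0$. The losses in the two inequalities of \eqref{jensen} are variances over the fixed finite set $S$, and they tend to zero. Hence for all $u,u',v\in S$,
\begin{equation}\label{near}
f(uv)f(u'v)^*\approx f(u)f(u')^*,\qquad |f(uv)|^2\approx|f(v)|^2.
\end{equation}
After multiplying $f$ by a unitary, we may assume that $h=f(1)$ is positive. The first relation with $u=u'$ gives $|f(uv)^*|^2\approx|f(u)^*|^2$, and with $u=u'=1$ it gives $|f(v)^*|^2\approx h^2$. The second relation with $v=1$ gives $|f(u)|^2\approx h^2$. Therefore
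\[|f(b)|^2\approx h^2\approx|f(b)^*|^2\quad\text{for all }b\in S^2,\qquad \|h^2\|_2\to1.\]

Write $f(b)=\pi(b)|f(b)|=|f(b)^*|\pi(b)$, where $\pi(b)$ is unitary, $\pi(1)=1$ and $\pi(J)=-1$. Positive matrices satisfy $\|X^{1/2}-Y^{1/2}\|_4^2\le\|X-Y\|_2$ \cite{Ando}. Thus $f(b)-\pi(b)h$ and $f(b)-h\pi(b)$ tend to zero in the $4$-norm. H\"older's inequality and \eqref{near} with $u'=1$ now give
\begin{equation}\label{almost}
\pi(u)h^2\approx h^2\pi(u),\qquad\big(\pi(uv)-\pi(u)\pi(v)\big)h^2\approx0.
\end{equation}

We pass to a corner as in Connes \cite[Section 1.2]{Connes}. For $P_t=1_{(t,\infty)}(h^4)$, a matrix $X$ and a unitary $Y$,
\[\int_0^\infty\|XP_t\|_2^2\,dt=\|Xh^2\|_2^2,\qquad
\int_0^\infty\|[Y,P_t]\|_2^2\,dt\le2\|h^2\|_2\|[Y,h^2]\|_2.\]
Sum these over the finitely many relations \eqref{almost}, and compare with $\int_0^\infty\|P_t\|_2^2\,dt\to1$. We obtain nonzero projections $P=P_t$ such that $[\pi(u),P]$ and $(\pi(uv)-\pi(u)\pi(v))P$ have $2$-norm $o(\|P\|_2)$ for all $u,v\in S$. In the tracial ultraproduct of the algebras $PM_mP$, the elements $P\pi(u)P$ are therefore unitaries which satisfy the defining relations of $\Gamma_0$. The resulting homomorphism maps $J$ to $-1$, contrary to Theorem \ref{gyz}.
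\end{proof}

The bound in Lemma \ref{strict} holds at every matrix level, so it is multiplicative. Given integers $n,L\ge1$, let $\Gamma_1$ be the quotient of $\Gamma_0^n$ in which the $n$ copies of $J$ are identified, and put $\Gamma=\Gamma_1^L$. The images of $J$ generate a central subgroup $Z\cong\Z_2^L$. Let $\Sigma\subset\Gamma$ be the image of the Cartesian product of $nL$ copies of $S$. Then $Z\Sigma=\Sigma$ and $\log|\Sigma^2|\le CnL$.

\begin{lemma}\label{tensor}
Let $U=V=\Sigma$. If $f:\Sigma^2\to M_m$ is contraction-valued and $\bar f(b)=\E_{\zeta\in Z}f(\zeta b)$, then $\|f-\bar f\|_\square\le2^L\gamma^n$.
\end{lemma}
\begin{proof}
The function $f-\bar f$ is the sum of the contraction-valued functions $f_\chi(b)=\E_\zeta\chi(\zeta)f(\zeta b)$ over the nontrivial characters $\chi$ of $Z$. Pull $f_\chi$ back to a function of $nL$ variables in $S^2$. This preserves the box norm: since $JS=S$, the uniform measure on the Cartesian product is mapped to the uniform measure on $\Sigma$. The pullback is odd under $J$ in at least $n$ variables.

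Now apply the map $\phi\mapsto|S|^{-1}[\phi(uv)]_{u,v\in S}$ to one variable at a time, using unnormalized Schatten norms. Each step produces a matrix-valued function of the remaining variables with the same parities. By \eqref{jensen} no step increases the $4$-norm. By Lemma \ref{strict} each odd variable decreases it by the factor $\gamma$. Hence $\|f_\chi\|_\square\le\gamma^n$.
\end{proof}

Lemma \ref{tensor} gives no information about $Z$-invariant functions. To remove them, we embed $\Gamma$ in a larger group in which $\Sigma^2$ lies in a single double coset of two finite subgroups.

For a group $H$ and a map $\theta:\Sigma^2\to H$, let $\mathcal G(H,\theta)$ be the bipartite multigraph on two copies of $H$ with an edge from $g$ to $g\theta(b)$ for each $(g,b)\in H\times\Sigma^2$.

\begin{lemma}\label{twist}
There are a finite group $G$ with $|\Sigma^2|\le|G|\le|\Sigma^2|^C$, a second copy $G'$ of $G$, and maps $\alpha:\Sigma^2\to G$, $\beta:\Sigma^2\to G'$ such that
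\begin{enumerate}
\item[i)] $\mathcal G(G,\alpha)$ and $\mathcal G(G',\beta)$ have girth at least $8$;
\item[ii)] for every $b\in\Sigma^2$, the operator
\[(T_b\phi)(g,g')=\E_{\zeta\in Z}\,\phi\big(g\alpha(\zeta b),\beta(\zeta b)g'\big)\]
has norm at most $\e=C(2^{-L}nL)^{1/2}$ on the mean zero subspace of $\ell_2(G\times G')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Free groups are residually finite, so there is a finite group $K$ in which no nontrivial reduced word of length at most $6$ is a law. Put $G=K^r$ with $r=\lceil C\log|\Sigma^2|\rceil$, and choose all values of $\alpha$ and $\beta$ independently and uniformly.

A cycle of length less than $8$ in $\mathcal G(G,\alpha)$ gives a reduced word $\alpha(b_1)\alpha(b_2)^{-1}\cdots\alpha(b_{2j})^{-1}$ with $j\le3$ which equals $1$. There are at most $3|\Sigma^2|^6$ such words, and each equals $1$ with probability at most $(1-|K|^{-6})^r$. The same holds for $\beta$. So i) fails with probability less than $\frac14$ if the constant in $r$ is large.

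Part ii) is the Alon--Roichman argument \cite{AR}. On the mean zero subspace, $T_b$ is an average of $2^L$ independent random unitaries with mean zero. The matrix Hoeffding inequality \cite[Theorem 1.3]{Tropp}, applied to their self-adjoint dilations, bounds the probability of $\|T_b\|>\e$ by $2|G|^2\exp(-2^L\e^2/8)$. The sum over $b$ is less than $\frac14$ if the constant in $\e$ is large.
\end{proof}

With a new letter $\omega$, define
\[\Lambda=\big\langle\, G*\Gamma*G',\ \omega\ \big|\ b=\alpha(b)\,\omega\,\beta(b)\text{ for all }b\in\Sigma^2\,\big\rangle.\]

\begin{lemma}\label{develop}
The maps $(g,b)\mapsto gb$ on $G\times\Gamma$, $(b,g')\mapsto bg'$ on $\Gamma\times G'$, and $(g,g')\mapsto g\omega g'$ on $G\times G'$ are injective as maps into $\Lambda$.
\end{lemma}
\begin{proof}
Consider the $2$-complex whose $1$-skeleton is a triangle and which has one $2$-cell attached along this triangle for each $b\in\Sigma^2$. Place $G,\Gamma,G'$ at the three vertices, and the trivial group at all edges and $2$-cells. Choose the twisting elements so that the corners of the cell $b$ carry $\alpha(b)^{-1}$, $b$ and $\beta(b)^{-1}$. There is no compatibility condition to check, since the dimension is two and the other local groups are trivial. Take the two edges at $\Gamma$ as a maximal tree and call the third edge $\omega$. The fundamental group of this complex of groups is then $\Lambda$.

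Make every $2$-cell a Euclidean triangle with angle $\pi/2$ at $\Gamma$ and angles $\pi/4$ at $G$ and $G'$. The vertex links in the local developments are $\mathcal G(\Gamma,\mathrm{id})$, $\mathcal G(G,\alpha)$ and $\mathcal G(G',\beta)$. The first is a simple bipartite graph, so its girth is at least $4$. The other two have girth at least $8$. Thus every cycle in a link has length at least $2\pi$, and the complex of groups is non-positively curved.

A non-positively curved complex of groups over a finite complex is developable, and its simply connected development is CAT(0) \cite[Theorem III.$\mathcal C$.4.17]{BH}. Hence $G,\Gamma,G'$ embed in $\Lambda$, and $\Lambda$ acts on a CAT(0) complex with trivial edge stabilizers. Each of the pairs $(G,\Gamma)$, $(\Gamma,G')$, $(G,\omega G'\omega^{-1})$ consists of the stabilizers of two adjacent vertices. An edge is the unique geodesic between its endpoints, so each pair has trivial intersection. This is the assertion.
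\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $U=G\Sigma$ and $V=\Sigma G'$. By Lemma \ref{develop}, uniform elements of $U$ and $V$ have the form $u=g\sigma$ and $v=\sigma'g'$, with all four factors independent and uniform. For $b=\sigma\sigma'$ we have
\[uv=g\alpha(b)\,\omega\,\beta(b)g'.\]
So $uv$ is uniform on $W=G\omega G'$, which we identify with $G\times G'$.

Let $f$ be as in ii), and put $f_{g,g'}(b)=f(gbg')$ for $b\in\Sigma^2$. Apply Jensen's inequality to $g'$ in the first expression of \eqref{box}, and then to $g$ in the second. This gives
\[\|f\|_\square^4\le\E_{g,g'}\|f_{g,g'}\|_\square^4.\]
Since $\bar f_{g,g'}(b)=(T_bf)(g,g')$ is a contraction, \eqref{jensen} and Lemma \ref{twist} ii), applied to each matrix entry, give
\[\E_{g,g'}\|\bar f_{g,g'}\|_\square^4\le\E_b\E_{g,g'}\tr|(T_bf)(g,g')|^2\le\e^2.\]
By Lemma \ref{tensor} and Minkowski's inequality,
\[\|f\|_\square\le\e^{1/2}+2^L\gamma^n.\]
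Choose $n=O(L)$ with $\gamma^n\le4^{-L}$. The right side is then at most $CL^{1/2}2^{-L/4}$, and $2^L\le|W|\le\exp(CL^2)$. It remains to take $L$ to be a large multiple of $\lceil\log(1/\eta)\rceil$.
\end{proof}

\section{Entanglement-assisted communication}
We first fix the model. A \emph{resource} consists of commuting von Neumann algebras $\mathcal M_A,\mathcal M_B\subset B(H)$ and a unit vector $\psi\in H$. It includes the work space of the players and any shared randomness. A \emph{protocol of cost $c$} is a sequence of $c$ unitaries on $H\ten\C^2$, alternately in $\mathcal M_A\ten M_2$ and depending on $x$, and in $\mathcal M_B\ten M_2$ and depending on $y$. They are applied to $\psi\ten\ket0$. After each move the message qubit passes to the other player, and at the end it is measured to give the output. Up to a constant factor, $c$ is the usual number of qubits exchanged. The protocol is \emph{one-way} if Bob only stores the qubits he receives until his last move.

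The quantity $Q^{co}$ allows all resources. The quantity $Q^*$ allows those with $H=H_A\ten H_B$, $\mathcal M_A=B(H_A)$ and $\mathcal M_B=B(H_B)$, in any dimension. Expanding each unitary into its four entries shows that the acceptance probability is $\langle\psi,\Omega_{xy}\psi\rangle$, where
\begin{equation}\label{expand}
0\le\Omega_{xy}\le1,\qquad\Omega_{xy}=\sum_{l=1}^{4^c}A_l(x)B_l(y),
\end{equation}
with contractions $A_l(x)\in\mathcal M_A$ and $B_l(y)\in\mathcal M_B$.

For the rest of the paper $k$ is large, and $\Lambda,U,V,W$ are given by Theorem \ref{A} with $\eta=2^{-k}$. Thus $2^k\le|W|\le2^{Ck^2}$. The indices $i,j,s$ range over $\Z_k$. For $\mathbf u\in U^k$ and $\mathbf v\in V^k$, the $s$-th \emph{diagonal} of their multiplication table is
\[w_s=(u_iv_{i+s})_{i\in\Z_k}\in W^k.\]
We define two random elements of $(W^k)^k$. To obtain $x=(x_s)$, choose $\mathbf u,\mathbf v$ uniformly. Independently keep each entry of each $w_s$ with probability $\frac14$, and otherwise replace it by a fresh uniform element of $W$. Let $y=(y_s)$ be uniform. Every $x_s$ is uniform on $W^k$, but the strings $x_s$ are not independent.

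We use the noncommutative Khintchine inequality \cite{LP}, \cite[Section 9.8]{Pisier}: for $p\ge2$, matrices $X_i$ and independent signs $\e_i$,
\begin{equation}\label{kh}
\Big\|\sum\e_iX_i\Big\|_p\le C\sqrt p\,\max\Big\{\Big\|\sum X_i^*X_i\Big\|_{p/2},\Big\|\sum X_iX_i^*\Big\|_{p/2}\Big\}^{1/2}.
\end{equation}
By symmetrization, $k$ independent self-adjoint contractions satisfy
\begin{equation}\label{indep}
\Big\|\sum(X_i-\E X_i)\Big\|_p\le C\sqrt{pk}.
\end{equation}
Similarly, independent matrices with $0\le X_i\le k$ satisfy, for $q\ge2$,
\begin{equation}\label{pos}
\Big\|\sum X_i\Big\|_q\le2\Big\|\sum\E X_i\Big\|_q+Cqk.
\end{equation}
Indeed, if $a$ is the left side, then \eqref{kh} and $X_i^2\le kX_i$ give $a\le\|\sum\E X_i\|_q+C\sqrt{qka}$. This is Rudelson's argument \cite{Rud}.

In the next three statements we assume $\log k\le p\le\sqrt k$. The first is the only place where Theorem \ref{A} ii) is used.

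\begin{lemma}\label{chaos}
Let $f_{ij}:W\to M_m$ be mean zero functions whose values are self-adjoint contractions. If $\sum_{i,j}\E f_{ij}^2\le k$, then
\[\Big\|\sum_{i,j}f_{ij}(u_iv_j)\Big\|_p\le Cp^{3/2}\sqrt k.\]
\end{lemma}
\begin{proof}
Put $d_{ij}=f_{ij}(u_iv_j)$. For $f,f'$ among the $f_{ij}$, \eqref{box} and the Cauchy--Schwarz inequality give
\begin{align*}
\|\E_vf(uv)\|_2^2&=\E_{v,v'}\tr\E_uf(uv)f(uv')\le\|f\|_\square^2,\\
\|\E_vf(uv)f'(u'v)\|_2^2&=\E_{v,v'}\tr\big(\E_u[f(uv')f(uv)]\,\E_{u'}[f'(u'v)f'(u'v')]\big)\\
&\le\|f\|_\square^2\|f'\|_\square^2.
\end{align*}
The first bound also holds with $u$ and $v$ exchanged. So by Theorem \ref{A} the contractions
\begin{equation}\label{small}
\E_{\mathbf u}d_{ij},\qquad\E_{\mathbf v}d_{ij},\qquad\E_{\mathbf v}(d_{ij}d_{i'j})\quad(i\ne i')
\end{equation}
have $2$-norm at most $\eta$. Their $p$-norm is therefore at most $\eta^{2/p}\le k^{-3}$.

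We may thus replace $d_{ij}$ by $(1-\E_{\mathbf u})(1-\E_{\mathbf v})d_{ij}$ at a total cost of at most $1$. Symmetrizing first in $\mathbf u$ and then in $\mathbf v$, we get
\[\Big\|\sum d_{ij}\Big\|_p\le1+4\Big\|\sum\e_i\e_j'd_{ij}\Big\|_p.\]
Let $D_j$ be the column $(d_{ij})_i$. As in \cite{HP}, apply \eqref{kh} in the signs $\e_i$, and then to the resulting column $\sum_j\e_j'D_j$. Normalizing the trace on $M_k$ costs only a factor $k^{1/p}\le e$, so
\[\Big\|\sum\e_i\e_j'd_{ij}\Big\|_p\le Cp\,\max\Big\{\Big\|\sum_{i,j}d_{ij}^2\Big\|_{p/2},\Big\|\sum_jD_jD_j^*\Big\|_{p/2}\Big\}^{1/2}.\]

Both terms in the maximum are at most $Cpk$. For the first, apply \eqref{pos} to the matrices $\sum_jd_{ij}^2$, which are independent given $\mathbf v$. Apply it again to the independent matrices $\sum_i\E_{\mathbf u}d_{ij}^2$, and use $\sum\E d_{ij}^2\le k$.

For the second, the matrices $D_jD_j^*$ are independent given $\mathbf u$ and bounded by $k$. The diagonal blocks of $\sum_j\E_{\mathbf v}D_jD_j^*$ have norm at most $k$. Its off-diagonal part is a sum of fewer than $k^3$ terms from \eqref{small}. So \eqref{pos} gives the bound.
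\end{proof}

\begin{prop}\label{khin}
Let $f_s:W^k\to M_m$ be mean zero functions whose values are self-adjoint contractions. Then
\[\Big\|\sum_sf_s(x_s)\Big\|_p\le Cp^{3/2}\sqrt k.\]
The same bound holds with $y$ in place of $x$.
\end{prop}
\begin{proof}
For $y$ this follows from \eqref{indep}. The strings $x_s$ are independent given $(\mathbf u,\mathbf v)$. By \eqref{indep} again, it suffices to bound the conditional expectation of the sum given $(\mathbf u,\mathbf v)$.

For $R\subset\Z_k$, let $f_s^R$ be the average of $f_s$ over the coordinates outside $R$. Let $R$ contain each index independently with probability $\theta$, and put
\[X(\theta)=\sum_s\E_Rf_s^R(w_s).\]
Then $X(0)=0$, and $X(\frac14)$ is the conditional expectation to be bounded. Moreover,
\[X'(\theta)=\sum_{s,i}\E_R\big[(f_s^{R\cup\{i\}}-f_s^R)(w_s)\ \big|\ i\notin R\big].\]

We realize the sets $R$ for all $s$ at once. Let $I,I'\subset\Z_k$ be independent random sets which contain each index independently with probability $\sqrt\theta$. Put $R_s=\{i\in I:i+s\in I'\}$. Conditioned on $i\notin I$ and $i+s\notin I'$, the set $R_s$ has the law of $R$ conditioned on $i\notin R$. Hence
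\begin{equation}\label{deriv}
X'(\theta)=(1-\sqrt\theta)^{-2}\,\E_{I,I'}\sum_{i\notin I,\ j\notin I'}d_{ij},
\end{equation}
where $d_{ij}=(f_s^{R_s\cup\{i\}}-f_s^{R_s})(w_s)$ with $s=j-i$.

Now fix $I$, $I'$, $(u_i)_{i\in I}$ and $(v_j)_{j\in I'}$. This fixes the coordinates of $w_s$ in $R_s$ for every $s$. So $d_{ij}$ is a mean zero function of the single product $u_iv_j$, with norm at most $2$. For fixed $s$, the $d_{i,i+s}$ are projections of $f_s(w_s)$ onto distinct independent coordinates. Therefore
\[0\le\E\Big(f_s(w_s)-\sum_id_{i,i+s}\Big)^2=\E f_s(w_s)^2-\sum_i\E d_{i,i+s}^2.\]
Summing over $s$ gives $\sum_{i,j}\E d_{ij}^2\le k$. Lemma \ref{chaos} applies to $d_{ij}/2$, with the missing terms set to zero. By \eqref{deriv}, $\|X'(\theta)\|_p\le Cp^{3/2}\sqrt k$ for $\theta\le\frac14$. Integration completes the proof.
\end{proof}

Call a family of density operators \emph{$p$-flat} if there is one finite rank projection $\Pi$ such that every member satisfies $\rho\le e^p\,\Pi/\Tr\Pi$. Write $\|\cdot\|_{S_1}$ for the trace norm.

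\begin{cor}\label{leak}
Let $\rho$ be a random density operator, jointly distributed with $x$, whose values form a $p$-flat family. Then
\[\frac1k\sum_s\E\big\|\E[\rho\,|\,x_s]-\E\rho\big\|_{S_1}\le Cp^{3/2}k^{-1/2}.\]
The same holds with $y$ in place of $x$.
\end{cor}
\begin{proof}
We work on the range of $\Pi$, of dimension $m$. Let $\phi_s(z)$ be the sign of $\E[\rho\,|\,x_s=z]-\E\rho$, and put $f_s=\frac12(\phi_s-\E\phi_s)$. The left side equals
\[\frac2k\,\E\tr\Big(m\rho\sum_sf_s(x_s)\Big).\]
Since $\|m\rho\|_1=1$ and $\|m\rho\|_\infty\le e^p$, we have $\|m\rho\|_{p/(p-1)}\le e$. Apply H\"older's inequality and Proposition \ref{khin}.
\end{proof}

We can now define the functions of Theorem \ref{B}. Let $\agr(z,z')$ be the fraction of coordinates in which $z,z'\in W^k$ agree. Define two subsets of $(W^k)^k$:
\begin{itemize}
\item $x\in\mathcal X$ if for some $(\mathbf u,\mathbf v)$ we have $\agr(x_s,w_s)\ge\frac15$ for all $s$;
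\item $y\in\mathcal Y$ if for every $(\mathbf u,\mathbf v)$ fewer than $30$ indices $s$ satisfy $\agr(y_s,w_s)>\frac1{10}$.
\end{itemize}
Put
\[F(x,y)=1\iff x\in\mathcal X,\ y\in\mathcal Y,\text{ and }x_s=y_s\text{ for some }s.\]
We encode elements of $W$ in binary and give $F$ the value $0$ on invalid encodings. Then $F$ is a total function on inputs of $O(k^4)$ bits.

For $F'$, Alice holds $(\mathbf u,\mathbf v)$ and Bob holds $(s,z)\in\Z_k\times W^k$. The value is $1$ if $\agr(z,w_s)\ge\frac15$, and $0$ if $\agr(z,w_s)\le\frac1{10}$. These inputs have $O(k^3)$ bits.

\begin{theorem}\label{upper}
We have $Q^{co}(F)=O(\log^2k)$ and $Q^{co}_\to(F')=O(\log k)$.
\end{theorem}
\begin{proof}
The players share EPR pairs and copies of $\delta_1\in\ell_2(\Lambda)$. Alice acts on $\ell_2(\Lambda)$ by left translations, and Bob by the right translations $r(w)\delta_g=\delta_{gw}$. Given $(\mathbf u,\mathbf v)$, Alice uses a controlled left translation to prepare
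\[\xi=\frac1{\sqrt{2k}}\Big(\sum_i\ket{0,i}\ten\delta_{u_i^{-1}}+\sum_j\ket{1,j}\ten\delta_{v_j}\Big)\in\C^{2k}\ten\ell_2(\Lambda).\]
She teleports the register $\C^{2k}$ to Bob with $O(\log k)$ bits. For any $s$ and $z\in W^k$, Bob can then measure the self-adjoint unitary
\[O_s(z)=\sum_i\Big(\ket{1,i+s}\bra{0,i}\ten r(z_i)+\ket{0,i}\bra{1,i+s}\ten r(z_i)^*\Big).\]
Since $u_i^{-1}z_i=v_{i+s}$ exactly when $z_i=u_iv_{i+s}$,
\begin{equation}\label{test}
\langle\xi,O_s(z)\xi\rangle=\agr(z,w_s).
\end{equation}
Hence a constant number of copies of $\xi$ suffices for $F'$.

For $F$, the players reject unless $x\in\mathcal X$ and $y\in\mathcal Y$, which they check locally. Alice chooses $(\mathbf u,\mathbf v)$ witnessing $x\in\mathcal X$. Call $s$ \emph{heavy} if $\agr(y_s,w_s)>\frac1{10}$. There are fewer than $30$ heavy indices.

In one trial, Alice sends $\ell=\lceil C\log k\rceil$ copies of $\xi$. Let $P_s$ be the spectral projection for $[\frac3{20},1]$ of the average of $O_s(y_s)$ over these copies. By \eqref{test} and Hoeffding's inequality,
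\[\|P_s\xi^{\ten\ell}\|\le k^{-2}\ \text{ if $s$ is not heavy},\qquad
\|(1-P_s)\xi^{\ten\ell}\|\le k^{-2}\ \text{ if }x_s=y_s.\]
Bob measures the $P_s$ in a uniformly random order and records the first index at which he succeeds.

Suppose $x_s=y_s$. With probability at least $\frac1{30}$, this $s$ precedes all other heavy indices. In that case the triangle inequality gives
\[\Big\|P_s\prod_{s'\text{ before }s}(1-P_{s'})\,\xi^{\ten\ell}\Big\|\ge1-k^{-1},\]
where the product is taken in the order of measurement. So a trial records $s$ with probability at least $\frac1{40}$.

The players run $100$ trials in parallel. Bob sends each recorded index $s'$ together with $12$ parities of $y_{s'}$, chosen by shared randomness. Alice accepts if for some $s'$ all of these agree with the parities of $x_{s'}$. A true index is missed with probability less than $0.08$. If there is none, she accepts with probability at most $100\cdot2^{-12}$. The two messages have $O(\log^2k)$ bits in total.
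\end{proof}

We turn to tensor product protocols. The first half of the following proof adapts \cite{CH}.

\begin{lemma}\label{flat}
Suppose that a tensor product protocol of cost $c\ge1$ has acceptance probabilities differing by at least $0.3$ under two input distributions. Then the shared vector can be replaced so that the difference is at least $\frac14$ and the following holds. If one player's input register is in a fixed pure state, then at each time the reduced states of this player, as the other input varies, form a $Cc$-flat family.
\end{lemma}
\begin{proof}
Write $\psi=\sum_{n\ge0}\psi_n$, where $\psi_n$ collects the Schmidt coefficients in $(2^{-n-1},2^{-n}]$. The coefficients of $\psi_n$ have sum at most $2^{n+1}\|\psi_n\|^2$. By H\"older's inequality, contractions $A,B$ therefore satisfy
\begin{equation}\label{cross}
|\langle\psi_n,(A\ten B)\psi_{n+j}\rangle|\le2^{1-j}\|\psi_n\|^2.
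\end{equation}
Split the indices into consecutive runs of length $2c+20$. Delete every $10^4$-th run, with the offset chosen so that the deleted part of $\psi$ has norm at most $10^{-2}$. Let $\phi_1,\phi_2,\dots$ be the parts of $\psi$ on the remaining maximal intervals. By \eqref{expand} and \eqref{cross},
\[\Big|\langle\psi,\Omega_{xy}\psi\rangle-\sum_l\langle\phi_l,\Omega_{xy}\phi_l\rangle\Big|\le2\cdot10^{-2}+2^{-18}\]
for all inputs. Hence for some $l$ the vector $\phi_l/\|\phi_l\|$ gives a difference of at least $\frac14$. It has finite Schmidt rank, and its nonzero coefficients differ by a factor at most $2^{Cc}$.

With this vector, Bob's initial state satisfies $\rho\le K\Pi/\Tr\Pi$ with $K=2^{Cc}$. We show that each transfer of the qubit multiplies $K$ by at most $4$, with $\Pi$ remaining independent of Alice's input. Bob's own moves only conjugate $\Pi$. When he receives the qubit, his new state is at most $2\rho\ten1$, and we replace $\Pi$ by $\Pi\ten1$. When he gives it away, we replace $\Pi$ by the support $\Pi'$ of its partial trace. This satisfies $\Pi\le\Pi'\ten1$ and $\Tr\Pi'\le2\Tr\Pi$. The same argument applies to Alice.
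\end{proof}

\begin{theorem}\label{lower}
We have $Q^*(F)=\Omega(k^{1/7})$ and $Q^*_\to(F')=\Omega(k^{1/3})$.
\end{theorem}
\begin{proof}
Consider a protocol of cost $c\le k^{1/3}$. Put $p=Cc+\log k$, with the constant of Lemma \ref{flat}. Then $p\le\sqrt k$.

We begin with $F'$. Choose $\mathbf u,\mathbf v,s$ uniformly. If $z=x_s$, then $F'=1$ with probability $1-o(1)$. If $z$ is independent and uniform, then $F'=0$ with probability $1-o(1)$. So Lemma \ref{flat} applies to these two distributions. In a one-way protocol, Bob's state $\rho$ before his last move depends only on $(\mathbf u,\mathbf v)$. The difference of the acceptance probabilities is therefore bounded by the left side in Corollary \ref{leak}. Thus $\frac14\le Cp^{3/2}k^{-1/2}$, and $c=\Omega(k^{1/3})$.

For $F$, let $\mu_0$ be the distribution in which the random inputs $x$ and $y$ are independent. To sample from $\mu_1$, choose $s$ and $z\in W^k$ uniformly, and condition $\mu_0$ on $x_s=y_s=z$. Since $x_s$ and $y_s$ are uniform, $\mu_0$ and $\mu_1$ have the same marginals. Hoeffding's inequality and union bounds give
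\[\mathbb P(x\notin\mathcal X)\le ke^{-k/200},\qquad
\mathbb P(y\notin\mathcal Y)\le|W|^{2k}k^{30}\big(2^k|W|^{-k/10}\big)^{30},\]
where we used $|U|,|V|\le|W|$. Both bounds tend to zero. So $F=1$ with probability $1-o(1)$ under $\mu_1$, whereas under $\mu_0$ this has probability at most $k|W|^{-k}$. We replace the shared vector as in Lemma \ref{flat}.

Run the protocol with the input registers in the states $\sum_x\sqrt{\mathbb P(x)}\ket x$ and $\sum_y\sqrt{\mathbb P(y)}\ket y$, using them only as controls. Let $\Psi_t$ be the global state after $t$ moves. Fix $(s,z)$. Let $\Psi_t^A$, $\Psi_t^B$ and $\Psi_t^{AB}$ be the unit vectors obtained when the input registers are conditioned on $x_s=z$, on $y_s=z$, and on both.

By Uhlmann's theorem there are unitaries $\mathsf A_t$ and $\mathsf B_t$, acting on the registers held at time $t$ by Alice and Bob respectively, with the following property. The number $\|\Psi_t^A-\mathsf A_t\Psi_t\|^2$ is at most the trace norm distance between Bob's reduced states in $\Psi_t^A$ and $\Psi_t$, and symmetrically for $\mathsf B_t$. Put
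\[\delta_t=\|\Psi_t^A-\mathsf A_t\Psi_t\|+\|\Psi_t^B-\mathsf B_t\Psi_t\|.\]
If $\rho_x$ is Bob's state when Alice's input is $x$, then the two reduced states above are $\E[\rho_x\,|\,x_s=z]$ and $\E\rho_x$. So Lemma \ref{flat} and Corollary \ref{leak}, applied to both players, give
\begin{equation}\label{delta}
\E_{s,z}\,\delta_t\le Cp^{3/4}k^{-1/4}.
\end{equation}

Following \cite{JRS}, we claim that $\Delta_t=\|\Psi_t^{AB}-\mathsf A_t\mathsf B_t\Psi_t\|$ satisfies
\begin{equation}\label{paste}
\Delta_{t+1}\le\Delta_t+\delta_t+\delta_{t+1}.
\end{equation}
Suppose that the next move is Alice's unitary $M$. The message qubit is hers at time $t$ and Bob's at time $t+1$, so $\mathsf B_t$ commutes with both $M$ and $\mathsf A_{t+1}$. Hence
\begin{align*}
\Psi_{t+1}^{AB}=M\Psi_t^{AB}&\approx\mathsf B_tM\mathsf A_t\Psi_t\approx\mathsf B_t\Psi_{t+1}^A\approx\mathsf B_t\mathsf A_{t+1}M\Psi_t\\
&=\mathsf A_{t+1}M\mathsf B_t\Psi_t\approx\mathsf A_{t+1}\Psi_{t+1}^B\approx\mathsf A_{t+1}\mathsf B_{t+1}\Psi_{t+1}.
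\end{align*}
The first error is $\Delta_t$, and the other four add up to $\delta_t+\delta_{t+1}$. This proves \eqref{paste}, since Bob's moves are symmetric.

At time zero we can choose $\mathsf A_0,\mathsf B_0$ on the input registers so that $\Delta_0=\delta_0=0$. Suppose that Bob holds the qubit at time $c$; the other case is symmetric. By \eqref{paste}, $\Psi_c^{AB}$ is within $3\sum_t\delta_t$ of $\mathsf A_c\Psi_c^B$, and $\mathsf A_c$ does not affect the output. Averaged over $(s,z)$, the acceptance probability of $\Psi_c^{AB}$ is that of $\mu_1$, and the acceptance probability of $\Psi_c^B$ is that of $\mu_0$. By \eqref{delta},
\[\frac14\le Cc\,p^{3/4}k^{-1/4}.\]
Since $p=Cc+\log k$, this gives $c=\Omega(k^{1/7})$.
\end{proof}

Theorem \ref{B} follows from Theorems \ref{upper} and \ref{lower}. For a given large $N$, choose $k$ of order $N^{1/4}$ for $F$ and of order $N^{1/3}$ for $F'$, and pad the inputs.

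\begin{rem}\label{sim}{\rm
The gap can never be more than exponential, by the simulation argument of \cite{SZ,LS}. By \eqref{expand}, the acceptance probability of a commuting protocol of cost $c$ is the inner product of the vectors $(A_l(x)^*\psi)_l$ and $(B_l(y)\psi)_l$. These have norm at most $2^c$, and each player knows one of them. With shared random projections, Bob can estimate their inner product to constant accuracy from $2^{O(c)}$ bits sent by Alice. Hence $Q^*_\to\le2^{O(Q^{co})}$ for every partial function. We have not optimized the exponents in Theorem \ref{B}, and we do not know whether $\log^2N$ can be replaced by $\log N$ in part i).}
\end{rem}

\end{document}
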